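\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{condition}{Condition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A postselection of rare clicks for device-independent key distribution down to the Eberhard limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In photonic device-independent quantum key distribution, the loss of photons is the main obstacle. With two measurement settings per party, a Bell inequality can be violated exactly when the detection efficiency $\eta$ exceeds the Eberhard limit $2/3$. A secret key has been certified only for $\eta\geq 68.5\%$, by numerical methods, and it has been unknown whether the two thresholds coincide. In this work, we prove that they do. More generally, two settings per party with efficiencies $\eta_A$ and $\eta_B$ allow a positive key rate if and only if $1/\eta_A+1/\eta_B<3$. The proposed protocol needs only pairs of qubits, has an explicit rate, and is secure against general attacks by devices with memory. It generates the key from a pair of settings at which the two detectors never click together, a property that loss cannot destroy. We also determine the critical exponent: against collective attacks, the optimal rate of standard protocols with binary settings and outcomes has the exact order $(\eta-2/3)^6$.
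\end{abstract}

\noindent
\textbf{Keywords:} Detection efficiency; Device independence; Hardy correlations; Random postselection; Weak Bell violations.

\section{Introduction}\label{Sec:1}

The idea of certifying a secret key through a Bell test goes back to \cite{ekert1991} and \cite{mayers1998}. It has developed into device-independent quantum key distribution (DIQKD), in which two parties, Alice and Bob, rely only on the observed inputs and outputs of their devices. Security against a quantum eavesdropper, Eve, was established first for collective attacks, where the devices act independently and identically in all rounds \citep{pironio2009}, and later for general attacks by devices with memory \citep{vazirani2014,arnon2018}.

This work concerns the smallest detection efficiency at which DIQKD is possible in the simplest Bell scenario, where each party has two settings. For nonlocality alone, the answer is classical. \cite{eberhard1993} showed that weakly entangled qubits violate a Bell inequality whenever $\eta>2/3$, and no violation occurs otherwise \citep{massar2003}. For unequal efficiencies, the condition becomes $1/\eta_A+1/\eta_B<3$ \citep{cabello2007}. Key distribution has appeared to need more. The protocol of \cite{pironio2009} requires $92.4\%$. Noisy preprocessing lowered the requirement to $83.2\%$ \citep{ho2020}, asymmetric Bell inequalities to $82.6\%$ \citep{woodhead2021}, and numerical entropy bounds to about $80\%$ \citep{brown2024}. A large further gain came from the random postselection of \cite{xu2022}, who certified a key against collective attacks at $68.5\%$ by semidefinite programming. The attacks of \cite{lukanowski2023} nearly match the thresholds of the best one-way protocols, but for random postselection they exclude only $\eta\leq 2/3$. To our knowledge, the interval between $2/3$ and $68.5\%$ has remained open even for collective attacks.

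There are two difficulties in closing this gap. First, nonlocality does not in general suffice for standard DIQKD protocols \citep{farkas2021}, and near the Eberhard limit the violation is extremely weak. It is of order $(\eta-2/3)^3$, while about a third of the photons are lost. Second, the announcements made in postselection depend on the outputs, so a device with memory can use them to leak earlier outputs \citep{sandfuchs2023}. Two recent preprints overcome the second difficulty by a sampling step, under which announcements concern only a random sample of the rounds \citep{memory2026,bound2026}. The former extends the value $68.5\%$ to general attacks, which is the best earlier result that we know in this scenario.

To overcome the first difficulty, we separate the two types of error in the raw key. We use the correlations of \cite{hardy1993}, for which one type has probability zero at every efficiency, and let postselection suppress the other type. We show that Eve's error probability on the remaining events is at least the Bell violation itself. Hence, an arbitrarily weak violation yields a key, and the thresholds for nonlocality and for key distribution coincide. The same bound, together with a matching attack, gives the order of the optimal rate. For general attacks, we adopt the sampling step of the two preprints above. We give our own proof of its security, so that no theorem of either preprint is needed.

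Section~\ref{Sec:2} describes the model and the notion of security. Section~\ref{Sec:3} presents the protocol and the main theorems, Section~\ref{Sec:4} evaluates the bounds, and Section~\ref{Sec:5} discusses their limitations. Complete proofs are given in the supplementary materials at the end of the paper.

\section{Background}\label{Sec:2}

\subsection{The model and notations}\label{Sec:2:1}

Alice and Bob choose settings $x,y\in\{0,1\}$ and obtain outcomes $a,b\in\{0,1\}$. A \emph{behavior} is the array of probabilities $P(ab|xy)$. It is \emph{no-signaling} if the marginals $P_A(a|x)$ and $P_B(b|y)$ do not depend on the other party's setting, \emph{quantum} if it arises from local measurements on a bipartite state, and \emph{local} if it is a mixture of deterministic no-signaling behaviors. We measure nonlocality by the expression of \cite{clauser1974},
\begin{equation}\label{Eq:J}
J(P)=P(11|11)+P(11|10)+P(11|01)-P(11|00)-P_A(1|1)-P_B(1|1).
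\end{equation}
The corresponding CHSH value is $2+4J$. Substituting the marginals shows that every no-signaling array, normalized or not, satisfies
\begin{equation}\label{Eq:J2}
\begin{aligned}
J(P)&=P(01|00)-P(01|10)-P(01|01)-P(10|11)\\
&=P(10|00)-P(10|01)-P(10|10)-P(01|11).
\end{aligned}
\end{equation}

Call an entry $P(ab|xy)$ \emph{winning} if $a\oplus b=(1-x)(1-y)$, and \emph{losing} otherwise. Adding the two lines of~\eqref{Eq:J2} shows that, for a behavior, $1-2J$ is the sum of the eight losing entries. The relabelings
\[
(x,b)\mapsto(x\oplus1,\,b\oplus y\oplus 1),\qquad (y,a)\mapsto(y\oplus1,\,a\oplus x\oplus1),\qquad (a,b)\mapsto(a\oplus1,\,b\oplus1)
\]
act transitively on the winning entries and on the losing entries, and so preserve $J$. Therefore, by~\eqref{Eq:J2},
\begin{equation}\label{Eq:win}
J(P)\leq\text{each winning entry of }P.
\end{equation}
A no-signaling behavior is local if and only if $-1\leq J\leq 0$ for each of the four ways of labeling the settings \citep{fine1982}.

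An honest device with efficiency $\eta\in(0,1]$ reports the outcome of an ideal measurement with probability $\eta$, and otherwise loses the photon. Losses are independent of each other and of everything else. Unless stated otherwise, a loss is recorded as the outcome $0$, and we call the outcome $1$ a \emph{click}. This model describes only the honest implementation and is not assumed in the security proofs. Throughout,
\[
\delta=3-\frac1{\eta_A}-\frac1{\eta_B},
\]
$\log$ is to base $2$, $h(\cdot)$ is the binary entropy, and $H(\cdot|\cdot)$ is the conditional von Neumann entropy.

\subsection{Attacks and security}\label{Sec:2:2}

Eve prepares the devices and keeps a quantum system $E$ of arbitrary finite dimension. In a single round, let $\sigma_{ab|xy}\geq0$ be her subnormalized state when the settings are $x,y$ and the outcomes are $a,b$. We call $\sigma$ an \emph{assemblage} if $\sum_b\sigma_{ab|xy}$ does not depend on $y$ and $\sum_a\sigma_{ab|xy}$ does not depend on $x$. Its total trace may be arbitrary. We write $J(\sigma)$ for the value of~\eqref{Eq:J} on the array $\Tr\sigma_{ab|xy}$.

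In a \emph{collective} attack, the same assemblage is used independently in every round. A \emph{general} attack is only required to satisfy the following condition.

\begin{condition}\label{Con:1}
(1) The rounds are sequential. Given any record of the earlier rounds, Eve's states for the current round form an assemblage.

\noindent (2) Alice and Bob have trusted random numbers, trusted classical processing and an authenticated public channel. Besides $E$, Eve receives only their public messages.
\end{condition}

These are the usual assumptions of DIQKD \citep[see, e.g.,][]{arnon2018}. Part (1) holds for quantum devices that cannot communicate during a round, even if they have unlimited memory and communicate between rounds.

A protocol either aborts publicly or outputs keys $K_A,K_B$ of length $\ell$. It is \emph{$\varepsilon$-secure} if, for every attack,
\[
\frac12\Big\|\rho^{\rm acc}_{K_AK_BE'}-2^{-\ell}\sum_k|kk\rangle\langle kk|\otimes\rho^{\rm acc}_{E'}\Big\|_1\leq\varepsilon,
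\]
where $\rho^{\rm acc}$ is the subnormalized state on not aborting, and $E'$ consists of $E$ and the public messages. A rate $R$ is \emph{achievable} if there are $N$-round protocols for which $\ell/N\to R$, $\varepsilon\to0$, and the honest devices abort with probability tending to $0$. Following \cite{farkas2021}, a protocol is \emph{standard} if the settings are drawn independently in each round from a fixed distribution and are later announced. Its classical processing may be arbitrary and two-way.

\section{The proposed method}\label{Sec:3}

\subsection{Why focus on a vanishing probability?}

The usual key settings are those at which the two detectors tend to click together. Losing either photon then creates an error, so errors of both types occur. Suppose instead that $P(11|00)=0$, and let Alice use $a$ and Bob use $1-b$ as their raw bits. Since loss only removes clicks, this zero persists at every efficiency, and the only error is the event that neither detector clicks.

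Now let each party keep every click, and keep a non-click with a small probability $\alpha$, as in \cite{xu2022}. The useful events $(a,b)=(1,0)$ and $(0,1)$ are kept by both parties with probability $\alpha$, whereas the error is kept with probability $\alpha^2$. The error rate can thus be made as small as we like. The question is whether Eve can tell the two useful events apart.

\subsection{A linear bound on the eavesdropper}

\begin{theorem}\label{Thm:single}
For every assemblage $\sigma$,
\begin{equation}\label{Eq:single}
\|\sigma_{10|00}-\sigma_{01|00}\|_1\leq\Tr(\sigma_{10|00}+\sigma_{01|00})-2J(\sigma).
\end{equation}
\end{theorem}

The proof is given in Section~\ref{S:1}. Theorem~\ref{Thm:single} says that, with probability at least $J$, exactly one detector clicks and Eve names the wrong one. It is a monogamy bound of the kind used for no-signaling adversaries \citep{acin2006}. The feature that matters here is that it involves only the two useful events. Postselection multiplies both by $\alpha$, so the secrecy is of order $\alpha J$, while error correction costs $O\{\alpha^2\log(1/\alpha)\}$.

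\subsection{The proposed protocol}\label{Sec:protocol}

Let $P$ be the honest behavior, $J=J(P)$, and $0<\alpha\leq1/2$. At the settings $(0,0)$, the probabilities of a jointly kept error and of a jointly kept round are
\[
e=P(11|00)+\alpha^2P(00|00),\qquad p=e+\alpha\{P(01|00)+P(10|00)\}.
\]
Define
\begin{equation}\label{Eq:r}
\zeta=\frac p4\,h\Big(\frac ep\Big),\qquad r=\frac{\alpha J}2-\zeta,\qquad \xi=\frac{r}{10\alpha},\qquad\gamma=\frac{r^2}{3000\,\alpha},\qquad n=\gamma N,
\end{equation}
and suppose that $r>0$. Since $J\leq1/2$, we have $r\leq\alpha/4$. The protocol has four steps.

\begin{enumerate}
\item \emph{Measurement.} In each round $i=1,\dots,N$, the parties choose uniform settings $x_i,y_i$ and record $a_i,b_i$. Alice sets a flag $f_i=1$ if $a_i=1$. If $a_i=0$, she sets $f_i=1$ with probability $\alpha$ and $f_i=0$ otherwise. Bob sets a flag $g_i$ from $b_i$ in the same way. Write $d_i=(x_i,y_i,a_i,b_i,f_i,g_i)$.

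\item \emph{Sampling.} After the last round, they publicly draw a set $\Gamma$ that contains each round independently with probability $\gamma$. The other rounds are discarded, and their data are never announced.

\item \emph{Testing.} For $i\in\Gamma$, they announce $x_i,y_i,f_i,g_i$. Such a round is a \emph{key round} if $x_i=y_i=0$ and $f_i=g_i=1$. For the other $i\in\Gamma$, they also announce $a_i,b_i$. They abort unless $\sum_{i\in\Gamma}w(d_i)\geq n(J-\xi)$, where
\[
w(d)=\begin{cases}2/(1-\alpha),& (x,y)=(0,0),\ a\neq b,\ fg=0,\\ -2,&(x,y)\neq(0,0),\ a\neq b,\\ 0,&\text{otherwise.}\end{cases}
\]

\item \emph{Hashing.} Define $u,v\in\mathbb F_2^N$ by $u_i=a_i$ and $v_i=1-b_i$ in the key rounds, and $u_i=v_i=0$ elsewhere. The parties publicly draw independent uniform binary matrices $M_1,M_2,M_3$ with $N$ columns and with
\[
\ell_1=\lceil n(\zeta+r/10)\rceil,\qquad \ell_2=\lceil nr/20\rceil,\qquad \ell=\lfloor nr/4\rfloor
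\]
rows, respectively. Alice announces $M_1u$ and $M_2u$. Among the vectors $z$ supported on the key rounds with $M_1z=M_1(u+v)$, Bob selects the one, $\hat z$, that is most likely under independent errors of probability $e/p$, breaking ties by a fixed rule. They abort unless $M_2\hat z=M_2(u+v)$. The keys are $K_A=M_3u$ and $K_B=M_3(v+\hat z)$.
\end{enumerate}

By~\eqref{Eq:J2}, the mean of $w$ under any no-signaling behavior is its value of $J$. In particular, the test counts the rounds with lost photons and makes no fair-sampling assumption.

\subsection{Asymptotic security}

\begin{theorem}\label{Thm:general}
Suppose that $r>0$. Then the protocol of Section~\ref{Sec:protocol} achieves the rate $r^3/(12000\,\alpha)$ against all attacks satisfying Condition~\ref{Con:1}. It is $\varepsilon$-secure with $\varepsilon=O(N^{-1/2})$, where the constant depends only on $P$ and $\alpha$.
\end{theorem}

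The proof is given in Section~\ref{S:2}. The following corollary shows that the hypothesis holds for an arbitrarily weak violation, provided that the double click is rare enough.

\begin{corollary}\label{Cor:zero}
(a) Suppose that $J>0$, and let $\alpha\in(0,1/2)$ solve $h(\alpha)=J/2$. If $P(11|00)\leq\alpha^2$, then a rate of at least $\alpha^2J^3/768000$ is achievable against general attacks.

(b) Every nonlocal quantum behavior with binary settings and outcomes that has a zero entry yields a positive key rate against general attacks.
\end{corollary}

\begin{remark}
Part (a) does not require an exact zero. A behavior with $J>0$ and $P(11|00)=0$ therefore still yields a key after any sufficiently small perturbation, such as dark counts or misalignment.
\end{remark}

\subsection{The exact threshold of detection efficiency}

For $0<s<1$ and $c=\sqrt{1-s^2}$, consider the two-qubit state
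\begin{equation}\label{Eq:state}
|\psi_s\rangle=\frac{c|00\rangle-s|01\rangle-s|10\rangle}{\sqrt{1+s^2}}.
\end{equation}
For either party, let an ideal click be the projection onto $|1\rangle$ at setting $0$, and onto $s|0\rangle+c|1\rangle$ at setting $1$. These are Hardy's correlations, which are known to reach the Eberhard limit for nonlocality \citep[see, e.g.,][]{calleja2026}. When $\delta>0$, the choice $s^2=2\delta/3$ gives a lossy behavior with
\begin{equation}\label{Eq:Jdelta}
P(11|00)=0,\qquad J=\frac{4\eta_A\eta_B\,\delta^3}{9(3+2\delta)}\geq\frac{\delta^3}{26}.
\end{equation}

\begin{theorem}\label{Thm:threshold}
(a) If $1/\eta_A+1/\eta_B<3$, then the state~\eqref{Eq:state} with $s^2=2\delta/3$ yields a positive key rate against general attacks. The rate is at least $c_0\delta^{15}/\log^2(2/\delta)$ for an absolute constant $c_0>0$.

(b) If $1/\eta_A+1/\eta_B\geq3$, then no honest implementation with two settings per party achieves a positive rate, even against collective attacks. This holds for every state, every finite number of outcomes, every way of recording losses, and every protocol.

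In particular, for equal efficiencies, DIQKD with two settings per party is possible if and only if $\eta>2/3$.
\end{theorem}

The proofs of~\eqref{Eq:Jdelta} and Theorem~\ref{Thm:threshold} are given in Section~\ref{S:3}. The new statement is part (a). Part (b) follows from a local model of the type in \cite{massar2003}, which we include for completeness.

\subsection{The optimal rate under weak violations}

Next, we ask how fast the rate must vanish at the threshold. Let $\eta_A=\eta_B=\eta$. Let $R(\eta)$ be the supremum of the rates achievable against collective attacks, over all standard protocols and all honest implementations with binary settings and outcomes in which a loss is recorded as a fixed outcome for each setting.

\begin{theorem}\label{Thm:exponent}
(a) If $J>0$ and $P(11|00)=0$, then standard protocols achieve the rate $J^2/24$ against collective attacks.

(b) There are absolute constants $0<c_1<c_2<\infty$ such that
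\[
c_1(\eta-2/3)^6\leq R(\eta)\leq c_2(\eta-2/3)^6\qquad\text{for all }2/3\leq\eta\leq1.
\]
\end{theorem}

The proof is given in Section~\ref{S:4}. For part (a), we combine Theorem~\ref{Thm:single} with noisy preprocessing \citep{ho2020}, which removes the logarithm from the cost of error correction. For the upper bound, we use a convex-combination attack \citep{farkas2021,lukanowski2023} in which Eve concentrates all the nonlocality in a fraction $12J$ of the rounds. Thus, the largest violation is of order $\delta^3$, and the best key rate is of the order of its square.

\subsection{Extensions}

Many protocols, including that of \cite{xu2022}, give Bob a third setting for key generation. If Alice has two settings with binary outcomes, then every nontrivial facet of the local polytope is a CHSH inequality, whatever the numbers of Bob's settings and outcomes \citep{pironio2014}. Each such inequality involves only two of Bob's settings. Hence, the behavior is still local when $\delta\leq0$, and Theorem~\ref{Thm:threshold} gives the exact threshold for these protocols as well.

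\section{Numerical illustration}\label{Sec:4}

Table~\ref{Tab:1} evaluates the closed forms in~\eqref{Eq:Jdelta} and Theorem~\ref{Thm:exponent}(a). The first two columns lie in the previously open interval. The constants are not optimized. At $\eta=0.8$, for example, \cite{xu2022} obtain the larger rate $7.9\times10^{-5}$ numerically, with a third setting for Bob.

\begin{table}[ht]
\centering
\begin{tabular}{c|cccc}
\toprule
$\eta$ & $0.67$ & $0.68$ & $0.70$ & $0.80$\\
\hline
$J$ & $2.2\times10^{-7}$ & $1.3\times10^{-5}$ & $1.9\times10^{-4}$ & $8.9\times10^{-3}$\\
$J^2/24$ & $2.0\times10^{-15}$ & $7.5\times10^{-12}$ & $1.6\times10^{-9}$ & $3.3\times10^{-6}$\\
\bottomrule
\end{tabular}
\caption{Bell violation and guaranteed key bits per round against collective attacks.}\label{Tab:1}
\end{table}

\section{Discussion}\label{Sec:5}

We have shown that, with two settings per party, key distribution tolerates exactly as much loss as nonlocality does. The argument rests on a zero probability that is stable under loss and on a bound for Eve that is linear in the violation. The same ingredients give the order of the optimal rate against collective attacks.

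The results concern feasibility rather than practical performance, and Theorem~\ref{Thm:exponent} shows that very small rates near the limit are unavoidable for the protocols it covers. Our rate against general attacks is smaller still, because of the sampling step, and we do not know its optimal exponent. Our proof also gives a security error that decays only polynomially in $N$. Finally, Bell violations below $2/3$ are possible with more settings and higher dimensions \citep{vertesi2010}, and our converse does not apply to them.

\section*{Supplementary materials}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{S.\arabic{subsection}}
\renewcommand{\theHsubsection}{S.\arabic{subsection}}

Besides strong subadditivity and elementary concentration inequalities, the security proofs use the following published facts.

\begin{itemize}
\item[(F1)] A channel contracts relative entropy at least as much as it contracts trace distance \citep{hirche2024}. In particular, suppose that $U$ is classical, $X$ is a bit, and $E$ is in the state $\omega_X$ given $(U,X)$. Then $I(U;E)\leq\frac12\|\omega_0-\omega_1\|_1\,I(U;X)$. The case of a uniform $U=X$ is due to \cite{briet2009}.

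\item[(F2)] For Hermitian matrices $H_0,\dots,H_N$,
\[
\Tr\exp\Big(\sum_jH_j\Big)\leq\sup_{t\in\mathbb R}\big\|e^{(1+\mathrm it)H_N/2}\cdots e^{(1+\mathrm it)H_0/2}\big\|_2^2 .
\]
This follows from the multivariate Golden--Thompson inequality of \cite{sutter2017} for the Schatten $2$-norm.

\item[(F3)] If $\frac12\|\tau-\tau'\|_1\leq\epsilon\leq1$, then $|H(A|B)_\tau-H(A|B)_{\tau'}|\leq2\epsilon\log\dim A+2$ \citep{winter2016}.
\end{itemize}

\subsection{Proof of Theorem~\ref{Thm:single}}\label{S:1}

Let $O$ be Hermitian with $\|O\|\leq1$, and put $\Pi=(I+O)/2$. The arrays $\Tr(\Pi\sigma_{ab|xy})$ and $\Tr\{(I-\Pi)\sigma_{ab|xy}\}$ are nonnegative and no-signaling. Apply the first line of~\eqref{Eq:J2} to the first array and the second line to the second. Adding the results gives
\begin{equation}\label{Eq:O}
\begin{aligned}
J(\sigma)&\leq\Tr(\Pi\sigma_{01|00})+\Tr\{(I-\Pi)\sigma_{10|00}\}\\
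&=\tfrac12\Tr(\sigma_{10|00}+\sigma_{01|00})-\tfrac12\Tr\{O(\sigma_{10|00}-\sigma_{01|00})\}.
\end{aligned}
\end{equation}
Taking $O$ to be the sign of $\sigma_{10|00}-\sigma_{01|00}$ proves~\eqref{Eq:single}. \qed

\subsection{Proof of Theorem~\ref{Thm:general}}\label{S:2}

A state on the record $D=(D_1,\dots,D_N)$ and $E$ is a family of positive operators $\rho(d)$ on $E$. Omitting some coordinates of $d$ means summing over them. We call a normalized state \emph{admissible} if, for all $i$ and $d_{<i}$, there is an assemblage $\sigma^{d_{<i}}$ with
\begin{equation}\label{Eq:adm}
\rho(d_{\leq i})=\tfrac14\,q(f_i|a_i)\,q(g_i|b_i)\,\sigma^{d_{<i}}_{a_ib_i|x_iy_i},
\end{equation}
where $q$ is the law of a flag. Under Condition~\ref{Con:1}, the state after step~1 is admissible and independent of $\Gamma$. Applying a fixed channel to $E$ preserves admissibility.

Among the $64$ values of $d_i$, let $+$ and $-$ denote the two values with $x=y=0$, $f=g=1$, and $(a,b)=(1,0)$ and $(0,1)$, respectively. Let $\varsigma(\pm)=\pm1$, and let $\varsigma=0$ on all other values. Define $C_i=*$ if $D_i\in\{+,-\}$, and $C_i=D_i$ otherwise. We write $C_\Gamma$ and $D_\Gamma$ for the restrictions to $\Gamma$.

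We will give $C_\Gamma$ to Eve. Lemmas~\ref{Lem:acc} and~\ref{Lem:sample} bound the von Neumann entropy of $D_\Gamma$ given her information. Lemma~\ref{Lem:spec} turns this into a statement that holds with high probability, and Lemma~\ref{Lem:hash} extracts the key.

\subsubsection*{Entropy of the sampled rounds}

The first lemma applies to any state dominated by an admissible one. Multivariate trace inequalities were used for related approximate chain rules by \cite{marwah2024}.

\begin{lemma}\label{Lem:acc}
Let $\rho$ be admissible, and let $\tau$ be a normalized state with $\tau(d)\leq e^{\kappa N}\rho(d)$ for all $d$. For $0<\beta\leq1/2$,
\[
\sum_{i=1}^NH(D_i|C_iD_{<i}E)_\tau\geq\frac\alpha2\,\E_\tau\sum_{i=1}^Nw(D_i)-N\Big(\frac\kappa\beta+3\alpha\beta\Big).
\]
\end{lemma}

\begin{proof}
For positive operators $X,Y$, apply (F1) to a uniform bit encoded in the normalized versions of $X\oplus Y$ and $Y\oplus X$. With $S(X)=-\Tr X\log X$, this gives
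\[
S(X)+S(Y)-S(X+Y)\geq\Tr(X+Y)-\|X-Y\|_1.
\]
Take $X=\tau(d_{<i},+)$ and $Y=\tau(d_{<i},-)$. Let $O_i(d_{<i})$ be the sign of $X-Y$, and define
\[
G_i(d_{\leq i})=\Big\{\frac\alpha2w(d_i)-|\varsigma(d_i)|\Big\}I+\varsigma(d_i)\,O_i(d_{<i}).
\]
We regard $G_i$, $\rho$ and $\tau$ as block-diagonal operators indexed by $d$. Summing over $d_{<i}$ gives
\[
H(D_i|C_iD_{<i}E)_\tau\geq\frac\alpha2\,\E_\tau w(D_i)-\Tr(\tau G_i).
\]
It remains to bound $\sum_i\Tr(\tau G_i)$.

Fix $d_{<i}$ and any assemblage $\sigma$ of total trace $T$, and put $\sigma(d_i)=\frac14q(f_i|a_i)q(g_i|b_i)\sigma_{a_ib_i|x_iy_i}$. By~\eqref{Eq:O},
\[
\sum_{d_i}\Tr\{G_i\sigma(d_i)\}=\frac\alpha2J(\sigma)-\frac\alpha4\Tr(\sigma_{10|00}+\sigma_{01|00})+\frac\alpha4\Tr\{O_i(\sigma_{10|00}-\sigma_{01|00})\}\leq0.
\]
The values $\pm$ have total weight at most $\alpha T/4$, and on them $w=0$ and $\|G_i\|\leq2$. On the other values, $\|G_i\|\leq2\alpha\leq1$. Since $e^z\leq1+z+z^2$ for $|z|\leq1$,
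\begin{equation}\label{Eq:mgf}
\sum_{d_i}\Tr\{e^{\beta G_i}\sigma(d_i)\}\leq\{1+\beta^2(\alpha+4\alpha^2)\}T\leq e^{3\alpha\beta^2}T.
\end{equation}

For $t\in\mathbb R$, let $V_i=e^{(1+\mathrm it)\beta G_i/2}$. The product $V_{i-1}\cdots V_1$ depends only on $d_{<i}$, so conjugating $\sigma^{d_{<i}}$ by it gives another assemblage. Applying~\eqref{Eq:mgf} for $i=N,\dots,1$ yields
\[
\Tr(V_N\cdots V_1\,\rho\,V_1^\dagger\cdots V_N^\dagger)\leq e^{3\alpha\beta^2N}.
\]
Let $\rho_\epsilon=\rho+\epsilon I$. By operator monotonicity of the logarithm, $\Tr\tau(\ln\tau-\ln\rho_\epsilon)\leq\kappa N$. The Gibbs variational principle and (F2) now give
\[
\beta\sum_i\Tr(\tau G_i)\leq\kappa N+\ln\Tr\exp\Big(\ln\rho_\epsilon+\beta\sum_iG_i\Big)\leq\kappa N+\ln\{e^{3\alpha\beta^2N}+O(\epsilon)\},
\]
where the last term is uniform in $t$. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{lemma}\label{Lem:sample}
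For every normalized state $\tau$ that does not depend on $\Gamma$,
\[
\E_\Gamma H(D_\Gamma|C_\Gamma E)_\tau\geq\gamma\sum_{i=1}^NH(D_i|C_iD_{<i}E)_\tau-6\gamma n.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_{>i}=\{j\in\Gamma:j>i\}$. By the chain rule and strong subadditivity,
\[
H(D_\Gamma|C_\Gamma E)\geq\sum_{i\in\Gamma}H(D_i|C_iD_{<i}C_{\Gamma_{>i}}E)=\sum_{i\in\Gamma}\big\{H(D_i|C_iD_{<i}E)-I_i\big\},
\]
where $I_i=I(D_i;C_{\Gamma_{>i}}|C_iD_{<i}E)$. The $i$-th summand depends on $\Gamma$ only through $\Gamma_{>i}$. In expectation, the sum over $i\in\Gamma$ is therefore $\gamma$ times the sum over all $i$. Since $C_i$ is a function of $D_i$, we have $I_i\leq I(D_i;C_\Gamma|D_{<i}E)$. Hence $\sum_{i=1}^NI_i\leq I(D;C_\Gamma|E)\leq6|\Gamma|$, and $\E|\Gamma|=n$.
\end{proof}

\subsubsection*{From entropy to a tail bound}

Fix an admissible state $\rho^0$. Let $W=\{d:\sum_{i=1}^Nw(d_i)\geq N(J-2\xi)\}$, and from now on let $\rho(d)=\rho^0(d)1_W(d)$, which has total trace at most $1$. For a function $T$ of the record and a value $t$ of $T$, write $\rho_t=\sum_{d:T(d)=t}\rho(d)$.

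Suppose that $T$ is a function of $T'$, and let $t$ denote the value of $T$ determined by a value $t'$ of $T'$. Write $\rho_t=\sum_\lambda\lambda P_{t,\lambda}$ and $\rho_{t'}=\sum_\mu\mu Q_{t',\mu}$ for the spectral decompositions over the nonzero eigenvalues. As in \cite{nussbaum2009}, define a measure and two random variables by
\begin{equation}\label{Eq:nu}
\nu(t',\mu,\lambda)=\mu\Tr(Q_{t',\mu}P_{t,\lambda}),\qquad Z=-\log\lambda,\qquad Z'=-\log\mu.
\end{equation}
The measure $\nu$ has mass at most $1$. Suppose that each $t$ corresponds to at most $k$ values $t'$. Since $\rho_{t'}\leq\rho_t$,
\begin{equation}\label{Eq:moments}
\int2^{Z-Z'}d\nu=\sum_{t'}\Tr(\rho_{t'}\rho_t^{-1}\rho_{t'})\leq1,\qquad\int2^{Z'-Z}d\nu\leq\sum_{t'}\Tr\rho_t\leq k,
\end{equation}
where inverses are taken on the support. Let $\nu_\Gamma$ be the measure for $T=C_\Gamma$ and $T'=D_\Gamma$, and put
\[
h_0=n(\zeta+r/2),\qquad\varpi_\Gamma=\nu_\Gamma(Z'-Z<h_0).
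\]

\begin{lemma}\label{Lem:spec}
$\E_\Gamma\varpi_\Gamma=O(1/n)$, with a constant that depends only on $P$ and $\alpha$.
\end{lemma}

\begin{proof}
We represent the event $Z'-Z<h_0$ by a vector. We show that this vector hardly depends on $\Gamma$, and that Lemmas~\ref{Lem:acc} and~\ref{Lem:sample} then force it to be short.

\emph{Step 1: the vector.} Let $\Delta=rn/50$. For $j\in\mathbb Z$, let $\chi_j(z)=\cos\{\pi(z/\Delta-j)/2\}$ if $|z/\Delta-j|<1$, and $\chi_j(z)=0$ otherwise. Then $\sum_j\chi_j^2=1$, and $z\mapsto(\chi_j(z))_j$ is Lipschitz into $\ell^2(\mathbb Z)$ with constant $\pi/(2\Delta)$.

Consider the Hilbert space of families $(X_d)_d$ of operators on $E$, with squared norm $\sum_d\|X_d\|_2^2$, and let $\Psi=(\rho(d)^{1/2})_d$. For a function $T$ of the record, let $L_T$ multiply $X_d$ on the left by $-\log\rho_{T(d)}$, defined to be $0$ on the kernel of $\rho_{T(d)}$. The map $U_TX=(\chi_j(L_T)X)_j$ is an isometry. Define
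\[
\Phi_\Gamma=U_{C_\Gamma}U_{D_\Gamma}\Psi,\qquad\text{with components}\qquad\Phi_\Gamma^{jk}=\chi_j(L_{C_\Gamma})\chi_k(L_{D_\Gamma})\Psi .
\]
Summing first over the records with a given value of $D_\Gamma$, we find $\|\Phi^{jk}_\Gamma\|^2=\int\chi_j(Z)^2\chi_k(Z')^2d\nu_\Gamma$.

Let $K=\lfloor h_0/\Delta\rfloor+2$, which does not depend on $n$. Let $\phi_\Gamma$ be the part of $\Phi_\Gamma$ with $-2\leq k-j\leq K$, and let $m_\Gamma=\|\phi_\Gamma\|^2$. If $-\Delta\leq Z'-Z<h_0$ and $\chi_j(Z)\chi_k(Z')\neq0$, then $(j,k)$ lies in this range. By Markov's inequality and the first bound in~\eqref{Eq:moments},
\begin{equation}\label{Eq:varpi}
\varpi_\Gamma\leq m_\Gamma+2^{-\Delta}.
\end{equation}

\emph{Step 2: stability in $\Gamma$.} Suppose that $T'$ splits each value of $T$ into at most $64$ values. The operators $P_{t,\lambda}Q_{t',\mu}$ for different $(\lambda,\mu)$ are orthogonal in the Hilbert--Schmidt inner product. Using $z^2\leq2(2^z+2^{-z})$ and~\eqref{Eq:moments}, we get
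\[
\|(U_{T'}-U_T)\Psi\|^2=\int\sum_j\{\chi_j(Z')-\chi_j(Z)\}^2d\nu\leq130\Big(\frac{\pi}{2\Delta}\Big)^2\leq\Big(\frac{18}\Delta\Big)^2.
\]
For $\Gamma^+=\Gamma\cup\{i\}$, write
\[
\Phi_{\Gamma^+}-\Phi_\Gamma=(U_{C_{\Gamma^+}}-U_{C_\Gamma})U_{D_{\Gamma^+}}\Psi+U_{C_\Gamma}(U_{D_{\Gamma^+}}-U_{D_\Gamma})\Psi .
\]
The second term has norm at most $18/\Delta$. In the first term, both $C_\Gamma$ and $C_{\Gamma^+}$ are functions of $D_{\Gamma^+}$, and every value $t$ of $D_{\Gamma^+}$ satisfies
\[
\sum_k\chi_k(-\log\rho_t)\,\rho_t\,\chi_k(-\log\rho_t)=\rho_t .
\]
Its norm therefore equals $\|(U_{C_{\Gamma^+}}-U_{C_\Gamma})\Psi\|\leq18/\Delta$. Let $\Gamma'$ be an independent copy of $\Gamma$. The Efron--Stein inequality, applied to each coordinate of the vector, gives
\begin{equation}\label{Eq:ES}
\E\|\Phi_\Gamma-\Phi_{\Gamma'}\|^2\leq2\gamma N(36/\Delta)^2=O(1/n).
\end{equation}

\emph{Step 3: low entropy on the vector's own sample.} Let $\hat E$ consist of $E$ and a classical register holding $(j,k)$. If $m_\Gamma>0$, define a normalized state on $D\hat E$ by
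\[
\tau_\Gamma(d)=\frac1{m_\Gamma}\sum_{-2\leq k-j\leq K}|jk\rangle\langle jk|\otimes(\Phi_\Gamma^{jk})_d\,(\Phi_\Gamma^{jk})_d^\dagger .
\]
Let $\bar j$ and $\bar k$ be the means of $j$ and $k$ in this state. The block $(c,j,k)$ of its marginal on $C_\Gamma\hat E$ is at most
\[
m_\Gamma^{-1}\chi_j(-\log\rho_c)^2\rho_c\leq m_\Gamma^{-1}2^{-(j-1)\Delta}I.
\]
Hence $H(C_\Gamma\hat E)\geq(\bar j-1)\Delta+\log m_\Gamma$.

The block $(t,j,k)$ of the marginal on $D_\Gamma\hat E$ has rank at most the number of nonzero eigenvalues $\mu$ of $\rho_t$, counted with multiplicity, such that $\chi_k(-\log\mu)\neq0$. Each of these exceeds $2^{-(k+1)\Delta}$ and is counted for at most $2(K+3)$ pairs $(j,k)$. Consider the operator that equals $2^{-(k+1)\Delta}$ times the support projection in each block. Its trace is at most $2(K+3)$, so nonnegativity of the relative entropy gives $H(D_\Gamma\hat E)\leq(\bar k+1)\Delta+\log\{2(K+3)\}$. Subtracting, and using $(K+2)\Delta\leq h_0+4\Delta$, we obtain
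\begin{equation}\label{Eq:low}
H(D_\Gamma|C_\Gamma\hat E)_{\tau_\Gamma}\leq n(\zeta+0.58r)+\log\frac{2(K+3)}{m_\Gamma}.
\end{equation}

\emph{Step 4: high entropy on a fresh sample.} Assume $n\geq1$. Fix a set $\Gamma'$ with $|\Gamma'|\leq2n$ and $m_{\Gamma'}\geq1/n$, and let $\tau=\tau_{\Gamma'}$. Let $\Lambda$ be the following channel from $E$ to $\hat E$. It guesses a value $t$ of $D_{\Gamma'}$ uniformly, computes the corresponding value $c$ of $C_{\Gamma'}$, applies the instrument with Kraus operators $\chi_j(-\log\rho_c)\chi_k(-\log\rho_t)$, and records $(j,k)$. The state $\Lambda(\rho^0)$ is admissible. Retaining only the correct guess shows that
\[
\tau(d)\leq\frac{64^{|\Gamma'|}}{m_{\Gamma'}}\Lambda\{\rho^0(d)\}\leq e^{9n}\Lambda\{\rho^0(d)\}.
\]
Moreover, $\tau$ is supported on $W$. Apply Lemma~\ref{Lem:acc} with $\kappa=9\gamma$ and $\beta=r/(30\alpha)$, and then Lemma~\ref{Lem:sample}. By~\eqref{Eq:r},
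\[
\frac\alpha2(J-2\xi)=\zeta+0.9r,\qquad\frac\kappa\beta=0.09r,\qquad3\alpha\beta=0.1r,\qquad6\gamma\leq\frac r{2000}.
\]
Therefore,
\begin{equation}\label{Eq:high}
\E_\Gamma H(D_\Gamma|C_\Gamma\hat E)_\tau\geq n(\zeta+0.7r).
\end{equation}

\emph{Step 5: comparison.} Keep $\Gamma'$ as in Step~4, and let $\theta_\Gamma=\|\phi_\Gamma-\phi_{\Gamma'}\|/\|\phi_{\Gamma'}\|$. Given $C_\Gamma$, the variable $D_\Gamma$ is equivalent to the $|\Gamma|$ bits $(a_i)_{i\in\Gamma}$.

If $\theta_\Gamma\leq1/2$, then $m_\Gamma\geq1/(4n)$ and the two normalized vectors are within distance $2\theta_\Gamma$. It follows that $\frac12\|\tau_\Gamma-\tau\|_1\leq2\theta_\Gamma$. By (F3) and~\eqref{Eq:low},
\[
H(D_\Gamma|C_\Gamma\hat E)_\tau\leq n(\zeta+0.58r)+\log\{8(K+3)n\}+2+4\theta_\Gamma|\Gamma|.
\]
This also holds if $\theta_\Gamma>1/2$, because the left side is at most $|\Gamma|$.

Take $n$ so large that $\log\{8(K+3)n\}+2\leq0.04rn$. Averaging over $\Gamma$ and using~\eqref{Eq:high} and $\E|\Gamma|^2\leq4n^2$, we get $0.08rn\leq8n(\E\theta_\Gamma^2)^{1/2}$. Hence
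\[
m_{\Gamma'}\leq(100/r)^2\,\E_\Gamma\|\Phi_\Gamma-\Phi_{\Gamma'}\|^2 .
\]
Finally, average over $\Gamma'$. The sets with $m_{\Gamma'}<1/n$ contribute at most $1/n$. So do those with $|\Gamma'|>2n$, by Chebyshev's inequality. By~\eqref{Eq:ES}, $\E m_{\Gamma'}=O(1/n)$, and~\eqref{Eq:varpi} completes the proof.
\end{proof}

\subsubsection*{Extraction of the key}

The next lemma is a version of the leftover hash lemma \citep{renner2005}.

\begin{lemma}\label{Lem:hash}
Fix $\Gamma$, and let $M$ be a uniform binary $L\times N$ matrix. Under $\rho$, consider the state of $(Mu,C_\Gamma,E)$ and the state in which $Mu$ is replaced by an independent uniform string. The trace norm of their difference has expectation at most $2\sqrt{\varpi_\Gamma}+2^{(L-h_0)/2}$.
\end{lemma}

\begin{proof}
Let $t$ range over the values of $D_\Gamma$, and write $t\to c$ if $c$ is the corresponding value of $C_\Gamma$. For fixed $c$, distinct $t$ give distinct strings $u(t)$. The trace norm in question is
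\[
\sum_{c}\sum_{k\in\mathbb F_2^L}\Big\|\sum_{t\to c}\big(1\{Mu(t)=k\}-2^{-L}\big)\rho_t\Big\|_1 .
\]
Split $\rho_t=\sum_{\mu,\lambda}\mu Q_{t,\mu}P_{c,\lambda}$ as $B_t+F_t$, where $B_t$ contains the terms with $\mu>2^{-h_0}\lambda$. Factoring out $\rho_t^{1/2}$ on the left and using H\"older's inequality gives
\[
\|B_t\|_1^2\leq\Tr\rho_t\sum_{\mu>2^{-h_0}\lambda}\mu\Tr(Q_{t,\mu}P_{c,\lambda}).
\]
Thus $\sum_t\|B_t\|_1\leq\sqrt{\varpi_\Gamma}$, and the $B_t$ contribute at most $2\sqrt{\varpi_\Gamma}$.

Let $X_{c,k}=\sum_{t\to c}(1\{Mu(t)=k\}-2^{-L})F_t$. Two distinct strings collide under $M$ with probability exactly $2^{-L}$, so the cross terms vanish in expectation, and
\[
\E\sum_{c,k}\|X_{c,k}\rho_c^{-1/2}\|_2^2\leq\sum_c\sum_{t\to c}\ \sum_{\mu\leq2^{-h_0}\lambda}\frac{\mu^2}\lambda\Tr(Q_{t,\mu}P_{c,\lambda})\leq2^{-h_0}.
\]
Since $\|X_{c,k}\|_1\leq\|X_{c,k}\rho_c^{-1/2}\|_2(\Tr\rho_c)^{1/2}$, the Cauchy--Schwarz inequality gives $\E\sum_{c,k}\|X_{c,k}\|_1\leq2^{(L-h_0)/2}$.
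\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:general}]
The rate is $\lim\ell/N=\gamma r/4=r^3/(12000\alpha)$.

\emph{Honest devices.} The test sum has mean $nJ$, so the test is passed with probability tending to $1$. Given the set of key rounds, the errors are independent with probability $e/p$. The negative log-likelihood of the error pattern is a sum of $N$ independent, identically distributed, bounded terms with total mean $n\zeta$. With probability tending to $1$, it is at most $n(\zeta+r/20)$. In that case at most $2^{n(\zeta+r/20)}$ patterns are at least as likely as the true one, and a union bound over $M_1$ shows that $\hat z\neq u+v$ with probability at most $2^{-nr/20}$.

\emph{Correctness.} Under any attack, $M_2$ is independent of $\hat z+u+v$. The probability of accepting with $K_A\neq K_B$ is therefore at most $2^{-\ell_2}$.

\emph{Secrecy.} For a fixed record $d\notin W$, the test sum has mean less than $n(J-2\xi)$ over $\Gamma$. Since $|w|\leq4$, Hoeffding's inequality shows that the test is passed with probability at most $\exp(-\gamma^2\xi^2N/8)$. Up to this error, we may replace $\rho^0$ by $\rho$.

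Let $M$ be the stack of $M_1,M_2,M_3$, which has $L\leq n(\zeta+0.4r)+2$ rows. By Lemmas~\ref{Lem:spec} and~\ref{Lem:hash}, $Mu$ is uniform and independent of $(\Gamma,C_\Gamma,M,E)$, up to an error in trace norm of
\[
2(\E\varpi_\Gamma)^{1/2}+2^{1-rn/20}=O(n^{-1/2}).
\]
The announcements in step~3 and the pattern $u+v$ are functions of $(\Gamma,C_\Gamma)$. Hence the decision to accept is a function of $(\Gamma,C_\Gamma,M)$. The only other messages are $M_1u$ and $M_2u$. It follows that, on acceptance, $K_A=M_3u$ is uniform and independent of $E'$ up to an error $O(n^{-1/2})$ in the subnormalized state. Adding the correctness error proves the theorem.
\end{proof}

\subsection{Proofs of Corollary~\ref{Cor:zero} and Theorem~\ref{Thm:threshold}}\label{S:3}

\begin{proof}[Proof of Corollary~\ref{Cor:zero}]
(a) We have $e\leq2\alpha^2$ and $p\leq2\alpha$. Since $p\,h(e/p)$ is nondecreasing in $p$,
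\[
4\zeta\leq2\alpha\,h\{e/(2\alpha)\}\leq2\alpha\,h(\alpha)=\alpha J.
\]
Thus $r\geq\alpha J/4$, and Theorem~\ref{Thm:general} applies.

(b) Flipping all of Bob's outcomes replaces $J$ by $-1-J$. By Fine's theorem, a nonlocal behavior can therefore be relabeled so that $J>0$. By~\eqref{Eq:win}, the zero entry is then a losing entry, and the relabelings of Section~\ref{Sec:2:1} move it to $P(11|00)$. Now apply part (a).
\end{proof}

\begin{proof}[Proof of~\eqref{Eq:Jdelta} and Theorem~\ref{Thm:threshold}(a)]
The state~\eqref{Eq:state} has no $|11\rangle$ component, so $P(11|00)=0$. Projecting either qubit onto $s|0\rangle+c|1\rangle$ leaves the other in the unnormalized state $-s^2(1+s^2)^{-1/2}|1\rangle$. With $t=s^4/(1+s^2)$, the lossy behavior satisfies
\[
P_A(1|1)=\eta_At,\quad P_B(1|1)=\eta_Bt,\quad P(11|10)=P(11|01)=\eta_A\eta_Bt,\quad P(11|11)=\eta_A\eta_Bc^2t.
\]
Therefore,
\begin{equation}\label{Eq:Js}
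J=\eta_A\eta_B\frac{s^4}{1+s^2}(\delta-s^2).
\end{equation}
For $0<\delta\leq1$, the choice $s^2=2\delta/3$ gives the equality in~\eqref{Eq:Jdelta}. The inequality follows from $3+2\delta\leq5$ and $\eta_A\eta_B\geq4/9$, the latter by the arithmetic--geometric mean inequality. The solution of $h(\alpha)=J/2$ is at least a constant multiple of $J/\log(2/J)$, so Corollary~\ref{Cor:zero}(a) gives the stated rate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:threshold}(b)]
Let $P^*$ be the ideal behavior, and record a loss as a separate outcome. We first show that the lossy behavior is local. Additional loss and any other recording are local operations, so we may assume $\delta=0$. Then $\eta_A+\eta_B=3\eta_A\eta_B$ and $\eta_A\eta_B\leq1/2$.

With probability $2\eta_B(1-\eta_A)$, Eve draws a uniform setting $x^*$, an outcome $a$ from $P_A^*(\cdot|x^*)$, and, for each $y$, an outcome $b_y$ from the conditional law of $b$ given $(a,x^*,y)$. Alice's device outputs $a$ if $x=x^*$ and a loss otherwise. Bob's device outputs $b_y$. With probability $2\eta_A(1-\eta_B)$, Eve does the same with the parties exchanged. These two probabilities add up to $2\eta_A\eta_B\leq1$. With the remaining probability, both devices output a loss.

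At any settings, both devices answer with probability $\eta_A\eta_B$, only Alice's with probability $\eta_A(1-\eta_B)$, and only Bob's with probability $\eta_B(1-\eta_A)$. In each case the answers follow $P^*$. Thus the attack reproduces the honest behavior, and any protocol accepts with the honest probability $p_{\rm acc}$.

Given Eve's variables, the devices are deterministic. Given also the public messages, the private random numbers of Alice and Bob are independent. Eve can therefore sample a copy of $K_B$ that agrees with $K_A$ as often as $K_B$ does. For an $\varepsilon$-secure protocol with $\ell\geq1$, this gives $p_{\rm acc}-\varepsilon\leq p_{\rm acc}/2+\varepsilon$, that is, $p_{\rm acc}\leq4\varepsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:exponent}}\label{S:4}

We use three further published results. Against collective attacks, the rate $I(U;Y)-I(U;E)$ is achievable from Alice's variable $U$ and Bob's variable $Y$ \citep{devetak2005}. If an attack reproduces the honest behavior and leaves Eve a classical variable, then the rate of any standard protocol is at most $\max_{x,y}I(a;b\,|F,x,y)$, where $F$ is any randomized function of her variable and the settings \citep{maurer1999,farkas2021}. Finally, every quantum behavior with binary settings and outcomes is a mixture of behaviors obtained by projective measurements on pure two-qubit states \citep{masanes2006}.

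\subsubsection*{Part (a) and the lower bound in part (b)}

The parties estimate $J$ and $e$ from a vanishing fraction of the rounds. They use the settings $(0,0)$ in a fraction of the rounds close to $1$, and postselect there with $\alpha=J/4$. In each jointly kept round, they draw a public uniform bit $T$ and set $X=a\oplus T$ and $Y=(1-b)\oplus T$. Alice obtains $U$ by privately flipping $X$ with probability $1/4$.

The bit $X$ is uniform and independent of $X\oplus Y$. By the concavity of $h$,
\[
I(U;Y)=1-h\Big(\frac14+\frac e{2p}\Big)\geq1-h\Big(\frac14\Big)-\frac{e}{2p}\log3 .
\]
By Theorem~\ref{Thm:single}, the trace distance between the states of $(E,T)$ given $X=0$ and $X=1$ is
\[
\frac1p\big\|\sigma_{11|00}+\alpha\sigma_{10|00}-\alpha\sigma_{01|00}-\alpha^2\sigma_{00|00}\big\|_1\leq1-\frac{2\alpha J}p .
\]
Hence (F1) gives $I(U;ET)\leq(1-2\alpha J/p)\{1-h(1/4)\}$. Since $e\leq\alpha^2$, the rate per round with settings $(0,0)$ is at least
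\[
2\{1-h(1/4)\}\alpha J-\tfrac12\alpha^2\log3\geq0.37\alpha J-0.8\alpha^2>J^2/24.
\]
This proves part (a). For equal efficiencies, $\delta=3(\eta-2/3)/\eta$, so~\eqref{Eq:Jdelta} gives the lower bound in part (b).

\subsubsection*{The upper bound in part (b)}

Since $R(\eta)\leq1$, and $R(2/3)=0$ by Theorem~\ref{Thm:threshold}(b), we may assume $0<\delta\leq1/60$. Then $\eta<0.68$. Relabel the outcomes so that every loss is recorded as $0$. Let $P^*$ be the ideal behavior, $J^*=J(P^*)$, and $m=P_A^*(1|1)+P_B^*(1|1)\leq2$. The lossy behavior $P$ has
\begin{equation}\label{Eq:lossy}
J=\eta^2J^*-\eta(1-\eta)m=\frac{\eta^2}2\{\delta m-(m-2J^*)\}.
\end{equation}
Tsirelson's bound $J^*\geq-(1+\sqrt2)/2$ gives $J\geq-2\eta+0.79\eta^2>-1$ for every labeling of the settings. A local behavior yields no key, as shown in Section~\ref{S:3}. By Fine's theorem, we may therefore label the settings so that $J>0$.

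\emph{Step 1: the violation is $O(\delta^3)$.} First let $P^*$ come from a pure two-qubit state $\psi$, with click projections $A,B$ at setting $0$ and $A',B'$ at setting $1$. Expanding the norms shows that
\begin{equation}\label{Eq:sos}
\epsilon^2:=m-2J^*=\|(A'-B')\psi\|^2+2\|(I-B)A'\psi\|^2+2\|(I-A)B'\psi\|^2+2\|AB\psi\|^2 .
\end{equation}
If $J>0$, then~\eqref{Eq:lossy} gives $\epsilon^2<\delta m$ and $J^*>m/4$. The projection $A'$ has rank one, since otherwise a winning entry of $P^*$ would vanish, contrary to~\eqref{Eq:win}. So the smaller squared Schmidt coefficient of $\psi$ is at most $\|A'\psi\|^2\leq m$, and $\psi$ is within $\sqrt{2m}$ of a unit product vector $\psi_A\otimes\psi_B$. It follows that
\[
\|A\psi_A\|\,\|B\psi_B\|\leq\epsilon+\sqrt{2m}\leq(1+\sqrt2)\sqrt m ,
\]
and hence $\min(\|A\psi\|,\|B\psi\|)\leq4m^{1/4}$. By symmetry, assume that $\|B\psi\|\leq4m^{1/4}$. By~\eqref{Eq:win} and~\eqref{Eq:sos},
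\begin{align*}
\frac m4<J^*\leq\langle A'\psi,B\psi\rangle&=\langle(A'-B')\psi,B\psi\rangle+\langle(I-A)B'\psi,B\psi\rangle+\langle B'\psi,AB\psi\rangle\\
&\leq8\epsilon m^{1/4}+\epsilon m^{1/2}\leq10\epsilon m^{1/4}.
\end{align*}
Thus $\epsilon^2\geq m^{3/2}/1600$. By~\eqref{Eq:lossy}, $J\leq\delta m-m^{3/2}/1600$, and maximizing over $m$ gives $J=O(\delta^3)$. Both this bound and the inequality $m\geq2J^*$ from~\eqref{Eq:sos} are preserved under mixtures, so they hold for every quantum $P^*$.

\emph{Step 2: the nonlocality fits into a fraction $12J$ of the rounds.} Put $\omega=12J$. From~\eqref{Eq:lossy} and $m\geq2J^*$, we have $J\leq\delta J^*$, so $\omega\leq J^*/5\leq1/10$. For $(x,y)\neq(0,0)$, losing one of two ideal clicks shows, by~\eqref{Eq:win}, that
\begin{equation}\label{Eq:room}
\min\{P(01|xy),P(10|xy)\}\geq\eta(1-\eta)P^*(11|xy)\geq J^*/5\geq\omega .
\end{equation}
Also, $P(00|00)\geq(1-\eta)^2\geq1/10\geq\omega$. So every losing entry of $P$ other than $P(11|00)$ is at least $\omega$.

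Let $Q$ be the lossless behavior of~\eqref{Eq:state} with $s^2=1/2$. Then $Q(11|00)=0$, and $J(Q)=1/12$ by~\eqref{Eq:Js}. The array $P-\omega Q$ therefore has nonnegative losing entries and $J(P-\omega Q)=0$.

We claim that it is a nonnegative combination of deterministic behaviors \citep[compare][]{bierhorst2016}. For each of the eight losing entries, there is a deterministic behavior whose only nonzero losing entry is that one, and it has $J=0$. The behavior whose winning entries all equal $1/2$ has no nonzero losing entry and has $J=1/2$. These nine arrays are linearly independent, so they form a basis of the nine-dimensional space of no-signaling arrays. The coordinates of an array in this basis are its eight losing entries and $2J$. This proves the claim.

\emph{Step 3: the attack.} In each round, Eve uses $Q$ with probability $\omega$, and otherwise uses a deterministic behavior from Step~2, so that the average is $P$. She records her choice. After the settings are announced, she sets $F={?}$ in all rounds that use $Q$ and in some deterministic rounds specified below. In the remaining rounds, she sets $F=(a,b)$. Only the event $F={?}$ contributes to $I(a;b\,|F,x,y)$.

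For $(x,y)\neq(0,0)$, we have $Q(01|xy)Q(10|xy)\leq Q(00|xy)Q(11|xy)$. Indeed, $Q(10|10)=Q(01|01)=0$, while at the settings $(1,1)$ the two sides are $1/144$ and $1/16$. Eve sets $F={?}$ in a fraction of the deterministic rounds with $a\neq b$. As this fraction runs from $0$ to $1$, the product of the two off-diagonal weights on $\{F={?}\}$ runs continuously from $\omega^2Q(01|xy)Q(10|xy)$ to $P(01|xy)P(10|xy)$. The latter is at least $\omega^2$ by~\eqref{Eq:room}. For some fraction, this product equals the product $\omega^2Q(00|xy)Q(11|xy)$ of the diagonal weights. Then $a$ and $b$ are independent given $F$.

For $(x,y)=(0,0)$, Eve sets $F={?}$ in all deterministic rounds with $a=b=0$. On $\{F={?}\}$, the outcomes $00$, $01$, $10$, $11$ have the weights $P(00|00)$, $\omega/3$, $\omega/3$, $0$. The $\chi^2$-divergence between their conditional law and the product of its marginals is
\[
\Big\{\frac{\omega/3}{P(00|00)+\omega/3}\Big\}^2\leq(40J)^2 .
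\]
The mutual information in bits is at most this quantity divided by $\ln2$. Hence the rate is $O(J^2)=O(\delta^6)$, with an absolute constant. \qed

\end{document}
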